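\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\HH{{\mathbb H}}
\def\Mod{{\rm Mod}}

\title{Surface bundles and the Gromov norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Gromov norm of a surface bundle $E$ over a surface, with non-injective monodromy, depends only on the monodromy group, the genus of the base, and the class of the base in the rational homology of that group. When this class vanishes the norm is exactly $6\chi(E)$. We also prove the inequality $\Vert E\Vert\geq 6\chi(E)+24|\sigma(E)|$ for all surface bundles. For surjective monodromy and a given fibre, it follows that the Gromov norm is a function of the Euler characteristic and the signature alone, and that it equals $6\chi(E)$ if and only if the signature vanishes.
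\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Gromov norm measures the size of a homology class at the archimedean place. For $z\in H_n(X,\R)$ it is the infimum $\Vert z\Vert_1$ of the $\ell^1$-norms of the singular cycles which represent $z$, and for a closed oriented manifold one writes $\Vert M\Vert:=\Vert[M]\Vert_1$ (see \cite{Gr}). In \cite{CC}, Connes and Consani attach a homology theory to the modules $\Vert H\R\Vert_\lambda$ at the archimedean place of $\overline{{\rm Spec}\,\Z}$. They show that the fundamental class of a Riemann surface comes from this theory precisely when $\lambda$ exceeds the Gromov norm, and L\"oh and Moraschini \cite{LM} extended this to all homology classes. What remains is to know the threshold itself. For a hyperbolic surface it is the characteristic number $2|\chi|$. In higher dimension exact values are scarce: among the locally symmetric spaces of non-compact type they are known for real hyperbolic manifolds \cite{Gr} and for quotients of $\HH^2\times\HH^2$ \cite{B1}.

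The natural objects to consider after Riemann surfaces are their families. By a \emph{surface bundle} we mean an oriented bundle $F\to E\to B$ whose fibre and base are closed connected oriented surfaces of genera $g\geq2$ and $h\geq 2$. It is determined by its monodromy $\rho:\pi_1(B)\to\Mod_g$, with values in the mapping class group \cite{EE}. Its Euler characteristic is $\chi(E)=4(g-1)(h-1)$, and we denote its signature by $\sigma(E)$.

Hoster and Kotschick \cite{HK} proved that $\Vert E\Vert\geq4\chi(E)$. Bucher \cite{B1,B2} obtained
\begin{equation}\label{bucher}
\Vert F\times B\Vert=6\chi(F\times B),\qquad \Vert E\Vert\geq6\chi(E).
\end{equation}
Bucher and Campagnolo \cite{BC} proved that $\Vert E\Vert\geq36|\sigma(E)|$, and improved \eqref{bucher} for certain bundles built from ramified covers. To our knowledge the value of $\Vert E\Vert$ has been computed only for finite monodromy, that is, when $E$ is covered by a product.

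Our main result is that, as soon as $\rho$ has a kernel, the norm retains very little of it.

\begin{thm}\label{compintro}
Let $E\to B$ and $E'\to B'$ be surface bundles with the same fibre and with bases of the same genus. Assume that the monodromy $\rho$ of $E$ is not injective, and let $H\subset\Mod_g$ be its image. If the monodromy $\rho'$ of $E'$ takes its values in $H$ and
\[
\rho_*[B]=\rho'_*[B']\in H_2(H,\Q),
\]
then $\Vert E\Vert\leq\Vert E'\Vert$. In particular the two norms are equal if $\rho'$ is also non-injective with image $H$.
\end{thm}

In the opposite direction we prove a lower bound in which the two characteristic numbers add up.

\begin{thm}\label{lowintro}
Every surface bundle satisfies $\Vert E\Vert\geq6\chi(E)+24|\sigma(E)|$.
\end{thm}

Since $2|\sigma(E)|\leq\chi(E)$ by \cite{Ko}, this contains both general bounds $6\chi(E)$ and $36|\sigma(E)|$. Taking a product for $E'$ in Theorem \ref{compintro} gives exact values.

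\begin{cor}\label{exactintro}
Let $E$ be a surface bundle with monodromy group $H$. If $\rho_*[B]=0$ in $H_2(H,\Q)$, then $\Vert E\Vert=6\chi(E)$.
\end{cor}

This applies to every bundle whose monodromy group has vanishing second Betti number, for instance a virtually free group.

Theorem \ref{lowintro} is proved in Section \ref{sectcircles}, from an inequality of Milnor--Wood type for a pair of flat circle bundles in degree four. Section \ref{sectsurfaces} contains the geometric part of the proof of Theorem \ref{compintro}. It is known that homologous surfaces over a group become equivalent after enough handles are added \cite{Li,DT}, but these handles change the norm. The difficulty is to compare arbitrarily large covers of $B$ and $B'$ while adding only a \emph{fixed} surface, whose contribution then disappears in the limit. This limit is taken in Section \ref{sectnorms}.

Section \ref{sectfull} treats bundles with surjective monodromy. Let $I_g\subset\Q$ be the set of their ratios $\sigma/\chi$, for a fibre of genus $g$.

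\begin{thm}\label{fullintro}
The set $I_g$ consists of the rational points of an interval symmetric about $0$ (reduced to $0$ for $g=2$). There is an even convex function $V_g:I_g\to\R$ with the following properties.

$(i)$ Every surface bundle with fibre of genus $g$ and surjective monodromy satisfies
\[
\Vert E\Vert=\chi(E)\,V_g\big(\sigma(E)/\chi(E)\big).
\]
For any other bundle with this fibre and with $\sigma/\chi\in I_g$, the right hand side is a lower bound for the norm.

$(ii)$ One has $V_g(0)=6$ and $V_g(\tau)\geq6+24|\tau|$. Thus, for surjective monodromy, $\Vert E\Vert=6\chi(E)$ if and only if $\sigma(E)=0$.

$(iii)$ There are constants $c,C>0$, independent of $g$, such that $V_g(\tau)\leq6+C|\tau|$ for $|\tau|\leq c$.
\end{thm}

In the language of \cite{CC}, and using \cite{LM}, the fundamental class of a bundle with surjective monodromy and signature zero lies in the range of $H_4(E,\Vert H\R\Vert_\lambda)\to H_4(E,\R)$ exactly when $\lambda>24(g-1)(h-1)$.

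We do not determine $V_g(\tau)$ for $\tau\neq0$. By $(iii)$ the signature term of Theorem \ref{lowintro} has the right order, uniformly in $g$, but we do not know whether $24$ is the best coefficient. For injective monodromy we obtain only lower bounds.

\section{Two flat circle bundles and the signature}\label{sectcircles}

In this section we construct a $4$-cocycle with values in $\{0,\pm1\}$ from two actions on the circle. It combines the products of orientation cocycles used separately in \cite{B1,B2} and in \cite{BC}. The new ingredient is the correcting cochain of Section \ref{sectpairings}.

\subsection{Cyclic orders on singular simplices}

Let $X$ be a connected CW complex, and let $\pi_1(X)$ act on $S^1$ by orientation preserving homeomorphisms, with Euler class $e\in H^2(X,\R)$. Choose an equivariant map of sets $\widetilde X\to S^1$. A lift of a singular $q$-simplex gives points $x_0,\ldots,x_q\in S^1$, and hence a cyclic order on $\{0,\ldots,q\}$: indices with the same image are placed consecutively, in increasing order. This cyclic order is independent of the lift and is compatible with passing to faces.

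For a $2$-simplex, let $a=1$ if the cyclic order is $(012)$ and $a=-1$ otherwise. Let ${\rm or}(x_0,x_1,x_2)\in\{0,\pm1\}$ be the orientation cocycle, which vanishes on degenerate triples and represents $-2e$ (see \cite{Fr}, Chapter 10; the sign convention plays no role below). Put $\kappa(x_0,x_1)=1$ if $x_0=x_1$, and $\kappa=0$ otherwise. On the triples $(x,x,y)$, $(y,x,x)$, $(x,y,x)$, $(x,x,x)$, both $a$ and $\delta\kappa$ take the values $1,1,-1,1$. Thus $a={\rm or}+\delta\kappa$, and $a$ is a cocycle representing $-2e$.

We now fix two actions, with Euler classes $e_1,e_2$ and associated cocycles $a,b$. On a $4$-simplex, write $a_{ij},b_{ij}$ for their values on the face $[0,i,j]$, and set
\begin{align*}
m&:=a_{12}b_{34}-a_{13}b_{24}+a_{14}b_{23}+a_{23}b_{14}-a_{24}b_{13}+a_{34}b_{12},\\
\epsilon_1&:=a_{12}a_{34}-a_{13}a_{24}+a_{14}a_{23},\\
\epsilon_2&:=b_{12}b_{34}-b_{13}b_{24}+b_{14}b_{23}.
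\end{align*}
We call a function of two cyclic orders on $\{0,\ldots,q\}$ \emph{alternating} if a permutation of the indices multiplies it by the sign of that permutation.

\begin{lem}\label{products}
The cochains $m,\epsilon_1,\epsilon_2$ are alternating cocycles. They represent $24\,e_1e_2$, $12\,e_1^2$ and $12\,e_2^2$ respectively.
\end{lem}
\begin{proof}
Since $a$ is a cocycle, each singular simplex carries a unique $2$-form with constant coefficients whose integrals over the $2$-faces are the values of $a$. In barycentric coordinates it is
\[
\omega_a=2\sum_{0<i<j}a_{ij}\,dt_i\wedge dt_j.
\]
By uniqueness these forms are compatible with faces and with permutations of the indices. Integration of simplicial forms is multiplicative in cohomology (\cite{Du}, Chapter 2). Hence the cochain
\[
\int_{\Delta^4}\omega_a\wedge\omega_b=\frac4{4!}\,m
\]
is an alternating cocycle representing $[a][b]=4e_1e_2$. The other two statements follow by taking the same action twice.
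\end{proof}

\subsection{The three pairings of four points}\label{sectpairings}

A cyclic order on $\{0,1,2,3\}$ divides this set into two pairs of opposite elements. We label the three possible pairings by the element $j\in\{1,2,3\}$ opposite to $0$, viewed in $\Z/3\Z$.

\begin{defn}
Let $j_1,j_2$ be the pairings given by the two cyclic orders on a $3$-simplex. We let $t\in\{0,\pm1\}$ be the residue of $j_1-j_2$ modulo $3$.
\end{defn}

A transposition of the indices fixes one pairing and exchanges the other two, so it acts on $\Z/3\Z$ as a reflection. Thus $t$ and $\delta t$ are alternating. They are unchanged when either cyclic order is reversed.

\begin{lem}\label{table}
The two cocycles
\[
c_\pm:=\tfrac1{12}\big(\pm3m-2\epsilon_1+8\epsilon_2+2\,\delta t\big)
\]
take their values in $\{0,\pm1\}$.
\end{lem}
\begin{proof}
All the terms are alternating, so we may assume that the first order is $(01234)$. Then $a_{ij}=1$ for $i<j$, and $\epsilon_1=1$. Reversing the second order changes the sign of $m$ and preserves the other terms, so it exchanges $c_+$ and $c_-$.

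Up to reversal there are twelve cyclic orders on five elements. The rotation $i\mapsto i+1$ modulo $5$ is even and preserves the first order. It divides the twelve orders into four orbits, of sizes $1,5,5,1$, whose members have respectively $5,3,2,0$ adjacent pairs in common with $(01234)$. On representatives of these orbits one finds
\[
\begin{array}{c|r|r|c|r}
\text{second order}&m&\epsilon_2&(t\circ\partial_0,\ldots,t\circ\partial_4)&\delta t\\ \hline
(01234)&2&1&(0,0,0,0,0)&0\\
(01243)&0&-1&(-1,-1,-1,0,0)&-1\\
(01342)&2&1&(-1,-1,0,-1,-1)&0\\
(03142)&4&-1&(1,-1,1,-1,1)&5
\end{array}
\]
The corresponding values of $(c_+,c_-)$ are $(1,0)$, $(-1,-1)$, $(1,0)$ and $(1,-1)$.
\end{proof}

\begin{prop}\label{milnorwood}
For any two actions of $\pi_1(X)$ on the circle as above and any $z\in H_4(X,\R)$, one has
\[
\Vert z\Vert_1\geq6\,|\langle e_1e_2,z\rangle|+|\langle8e_2^2-2e_1^2,z\rangle|.
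\]
\end{prop}
\begin{proof}
By Lemma \ref{products}, $c_\pm$ represents $\pm6e_1e_2+8e_2^2-2e_1^2$. By Lemma \ref{table}, $|\langle c_\pm,z\rangle|\leq\Vert z\Vert_1$. Choose the sign for which the two contributions add up.
\end{proof}

\subsection{The lower bound for surface bundles}

\begin{proof}[Proof of Theorem \ref{lowintro}]
Let $p:E\to B$ be the projection and $T_p$ the tangent bundle along the fibres. The group $\pi_1(E)$ acts on the boundary circle of $\pi_1(B)$. It also acts, by conjugation, on the boundary circle of its normal subgroup $\pi_1(F)$. Up to sign, the Euler classes of these actions are $e_1=e(p^*TB)$ and $e_2=e(T_p)$; the second identification is due to Morita \cite{Mo}. One has $e_1^2=0$ and $TE=p^*TB\oplus T_p$. Thus $e(TE)=e_1e_2$ and $p_1(TE)=e_2^2$, so that
\[
\langle e_1e_2,[E]\rangle=\chi(E),\qquad\langle e_2^2,[E]\rangle=3\sigma(E).
\]
Now apply Proposition \ref{milnorwood} to $z=[E]$.
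\end{proof}

\begin{rem}
For a smooth holomorphic family of curves the inequality reads $\Vert E\Vert\geq6\chi(E)+8\,\omega_{E/B}^2$. By Arakelov's theorem \cite{Ar}, $\omega_{E/B}^2>0$ unless the family is isotrivial. Hence $\Vert E\Vert=6\chi(E)$ characterizes the isotrivial families among the holomorphic ones.
\end{rem}

\section{Surfaces over a group}\label{sectsurfaces}

This section involves neither the fibre nor the norm. Its purpose is to construct maps of large degree between surfaces which respect given homomorphisms to a group (Proposition \ref{maps}). We proceed in three steps. We recall how homologous surfaces become equivalent after stabilization. We then show that a kernel produces a trivial handle in a finite cover. Finally we use a single stabilization repeatedly along a cyclic cover.

\subsection{Trivial handles}

Fix a group $H$ and a pointed Eilenberg--Mac Lane space $K=K(H,1)$.

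\begin{defn}
An \emph{$H$-surface} is a compact connected oriented surface $S$ with a map $S\to K$. It is \emph{full} if $\pi_1(S)\to H$ is onto. We write $S\simeq S'$ if there is an orientation preserving homeomorphism which commutes up to homotopy with the maps to $K$. For surfaces with a common boundary, the homeomorphism and the homotopy are taken relative to that boundary.
\end{defn}

A closed $H$-surface has a class $[S]\in H_2(H,\Z)$. Connected sums are formed along marked discs which are mapped to the base point, and $NA$ denotes the sum of $N$ copies of $A$. We let $T$ be the torus with the constant map. The map $S\#T\to K$ factors through the collapse $S\#T\to S$, so the position of this \emph{trivial handle} does not matter.

The following lemma is Livingston's stabilization argument \cite{Li} (see also \cite{DT}, Section 6). We include the proof since we need it for arbitrary $H$ and for surfaces with boundary. To \emph{add a tube} to $S$ is to attach an orientable three-dimensional $1$-handle to $S\times[0,1]$ along two discs in the interior of $S\times\{1\}$, to extend the map to $K$ over this handle, and to take the new upper boundary.

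\begin{lem}\label{stable}
$(i)$ If $S_1$ is obtained from a full $H$-surface $S$ by adding a tube, then $S_1\simeq S\#T$.

$(ii)$ Let $S,S'$ be full $H$-surfaces with the same boundary, on which their maps agree. Assume that $\chi(S)=\chi(S')$ and that $[S\cup-S']=0$ in $H_2(H,\Z)$. Then $S\#kT\simeq S'\#kT$ for some $k\geq 0$.
\end{lem}
\begin{proof}
$(i)$ The core of the handle, followed by a path in $S$ between its feet, is a loop. Since $S$ is full, the path can be chosen so that this loop is null-homotopic in $K$. Slide one foot along the path until both feet lie in a small disc. The union of this disc and the handle then has trivial image in $H$. After a homotopy it is mapped to the base point, which gives $S\#T$.

$(ii)$ Oriented bordism agrees with integral homology in degree two. Hence $S\cup-S'$ bounds a compact connected oriented $3$-manifold over which the map to $K$ extends. View this manifold as a cobordism from $S$ to $S'$, relative to the boundary. It has a handle decomposition consisting of $1$-handles followed by $2$-handles. The level surface between the two kinds of handles is obtained by adding tubes to $S$, and also by adding tubes to $S'$. By $(i)$ we get $S\#kT\simeq S'\#k'T$, and the Euler characteristics give $k=k'$.
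\end{proof}

\subsection{A trivial handle in a finite cover}

We use the following theorem of Scott \cite{Sc}. Let $B=\HH^2/\pi$ be a closed hyperbolic surface, $L\subset\pi$ a finitely generated subgroup, and $Y\subset\HH^2/L$ a compact set. Then there is a subgroup $\pi'$ of finite index in $\pi$, containing $L$, such that $Y$ embeds in $\HH^2/\pi'$.

\begin{lem}\label{handle}
Let $B$ be a full closed $H$-surface of genus at least $2$, and assume that $\rho:\pi_1(B)\to H$ is not injective. There exist a full closed $H$-surface $A$ and an integer $d\geq1$ such that, for every $N\geq1$, the $H$-surface $NA\#T$ is equivalent to a cover of $B$ of degree $Nd$.
\end{lem}
\begin{proof}
Write $B=\HH^2/\pi$. For $1\neq k\in\pi$ let $k^+$ and $k^-$ be its attracting and repelling fixed points. Every open arc of $\partial\HH^2$ contains both fixed points of some non-trivial element of $\ker\rho$. Indeed, take $1\neq k\in\ker\rho$ and an element $u\in\pi$ with $u^+$ in the arc and distinct from $k^\pm$. Then $u$ and $k$ have no common fixed point, and $u^nku^{-n}$ has the required property for large $n$.

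Next we show that for any two closed half-planes $U^-,U^+$ and any $x\in\pi$ there is $\gamma\in\pi$ with
\begin{equation}\label{ping}
\rho(\gamma)=\rho(x),\qquad\gamma(\HH^2\setminus U^-)\subset U^+.
\end{equation}
Let $J^\pm$ be the open boundary arcs of $U^\pm$. Choose $k_1\in\ker\rho$ with both fixed points in $J^-$, and then $k_2\in\ker\rho$ with both fixed points in $J^+\setminus\{xk_1^+\}$. For large $n$, the element $xk_1^n$ sends $\HH^2\setminus U^-$ into a small neighbourhood of $xk_1^+\neq k_2^-$. Hence $\gamma=k_2^nxk_1^n$ satisfies \eqref{ping}.

Let $x_1=x_2=1$, and let $x_3,\ldots,x_r$ generate $\pi$. Choose $2r$ half-planes $U_i^\pm$ with disjoint closures in $\HH^2\cup\partial\HH^2$, such that $U_1^-,U_2^-,U_1^+,U_2^+$ occur in this cyclic order. Apply \eqref{ping} to obtain $\gamma_1,\ldots,\gamma_r$, and shrink $U_i^+$ to the closure of $\gamma_i(\HH^2\setminus U_i^-)$. The $\gamma_i$ generate a Schottky group $L$ with $\rho(L)=H$. The surface $\HH^2/L$ is obtained from the convex region outside the half-planes by pairing its sides.

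For $i=1,2$, join a point on the boundary geodesic of $U_i^-$ to its image under $\gamma_i$ by a geodesic segment. These two segments cross exactly once. They project to simple closed curves in $\HH^2/L$ whose union has as regular neighbourhood a one-holed torus $Y$, with $\pi_1(Y)=\langle\gamma_1,\gamma_2\rangle\subset\ker\rho$.

By Scott's theorem, $Y$ embeds in a finite cover $B_1\to B$ with $L\subset\pi_1(B_1)$. Let $d$ be its degree. The surface $B_1$ is full, and its map to $K$ is null-homotopic on $Y$. Thus $B_1\simeq A\#T$ with $A$ full. Finally, a cyclic cover of $T$ of degree $N$ induces a cyclic cover $NA\#T\to A\#T$.
\end{proof}

One may replace $(A,d)$ by $(nA,nd)$, so $d$ can be taken divisible by any given integer.

\subsection{Exchanging the blocks of a cyclic cover}

\begin{prop}\label{maps}
Let $B$ be as in Lemma \ref{handle}. Let $B'$ be a closed $H$-surface of the same genus, with $[B']=[B]$ in $H_2(H,\Q)$. Let $B'_N$ be the cyclic cover of $B'$ of degree $N$ dual to a non-separating simple closed curve. There exist a closed $H$-surface $C$ and an integer $d\geq1$ such that, for every $N\geq1$, there is a map
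\[
B'_{Nd}\#C\longrightarrow B
\]
of degree $(N+1)d$ which commutes up to homotopy with the maps to $K$. Here the sum is formed along one lift of a fixed disc in $B'$.
\end{prop}
\begin{proof}
After a homotopy, the map $B'\to K$ is of the form $(\theta,s)\mapsto\gamma(\theta)$ on a collar $S^1\times[0,1]$ of the curve. We may assume that the loop $\gamma$ sends an arc $J\subset S^1$ to the base point.

Call \emph{block} an $H$-surface with two boundary circles, one incoming and one outgoing, both mapped by $\gamma$. Blocks can be concatenated, and a block can be closed up by gluing its two ends. Cutting $B'$ along $S^1\times\{1\}$ gives a block $P$, and closing up $P^N$ gives $B'_N$. For a closed $H$-surface $A$, let $\langle A\rangle$ be the block $(S^1\times[0,1])\#A$, where the sum is formed inside the strip $J\times[0,1]$. This strip is mapped to the base point, and two discs in it can be exchanged by a homeomorphism supported in the strip. Hence
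\begin{equation}\label{commute}
\langle A\rangle\langle A'\rangle\simeq\langle A\#A'\rangle\simeq\langle A'\rangle\langle A\rangle.
\end{equation}

Take $A$ and $d$ from Lemma \ref{handle}, with $d$ so divisible that $d[B']=d[B]=[A]$ in $H_2(H,\Z)$. The blocks $P^d\langle A\rangle$ and $\langle A\rangle\langle A\rangle$ are both full. They have the same Euler characteristic, since
\[
\chi(P^d)=d\chi(B)=\chi(A\#T)=\chi(\langle A\rangle).
\]
The class of their union, with one orientation reversed, is the difference of the classes of the two closed-up surfaces. This difference is $d[B']+[A]-2[A]=0$. By Lemma \ref{stable} $(ii)$ there is $k$ such that $C:=A\#kT$ satisfies
\[
P^d\langle C\rangle\simeq\langle A\rangle\langle C\rangle\simeq\langle C\rangle\langle A\rangle,
\]
where the second equivalence is \eqref{commute}. The block $\langle C\rangle$ is recovered after the exchange, so it can be used again. By induction,
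\[
P^{Nd}\langle C\rangle\simeq\langle C\rangle\langle A\rangle^N.
\]

Closing up both sides gives $B'_{Nd}\#C\simeq T_\gamma\#C\#NA$, where $T_\gamma$ is the torus $S^1\times S^1$ mapped by $(\theta,s)\mapsto\gamma(\theta)$. This map extends over a solid torus, so the summand $T_\gamma$ is a tube added to the full surface $C\#NA$. By Lemma \ref{stable} $(i)$,
\[
B'_{Nd}\#C\simeq(N+1)A\#(k+1)T.
\]
Collapsing $k$ trivial handles gives a map of degree one onto $(N+1)A\#T$, and this surface covers $B$ with degree $(N+1)d$.
\end{proof}

\section{Comparison of Gromov norms}\label{sectnorms}

We now pass from the bases to the total spaces. Let $F$ be any closed connected oriented manifold, and fix an oriented bundle with fibre $F$ over $K$. For an $H$-surface $S$, let $E(S)$ be the total space of its pull-back to $S$. A map of degree $n$ between closed $H$-surfaces, commuting up to homotopy with the maps to $K$, lifts to a map of degree $n$ between the total spaces.

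We use two standard properties \cite{Gr}. A map $M\to M'$ of degree $n$ gives $\Vert M\Vert\geq|n|\,\Vert M'\Vert$, and equality holds for coverings.

\subsection{Removing one fibre from a cyclic cover}

Cyclic covers make a bounded error negligible, as in the classical computation of the norm of a surface, which is also the last step of \cite{CC}. We need the following form of this device.

Let $p:E\to B$ be an oriented bundle with fibre $F$ over a closed oriented surface, and let $D\subset B$ be a closed disc. Fix a fundamental cycle $s$ of the boundary of $E^\circ:=E\setminus p^{-1}({\rm int}\,D)$. Let $B_N\to B$ be the cyclic covers defined by a fixed surjection $\pi_1(B)\to\Z$, and let $E_N$ be the induced bundles. Choose one lift $D_N\subset B_N$ of $D$, and let $E_N^\circ$ be the part of $E_N$ over $B_N\setminus{\rm int}\,D_N$. Its boundary is identified with that of $E^\circ$.

\begin{lem}\label{puncture}
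As $N\to\infty$, the manifold $E_N^\circ$ has relative fundamental cycles with boundary $s$ and with norm at most $N\Vert E\Vert+o(N)$.
\end{lem}
\begin{proof}
Let $z$ be a fundamental cycle of $E$ with norm at most $\Vert E\Vert+\varepsilon$. Choose relative fundamental cycles $u$ of $E^\circ$ and $v$ of $p^{-1}(D)$ with $\partial u=s=-\partial v$. Then $z=u+v+\partial w$ for a finite chain $w$.

Denote by a tilde the sum of all lifts of a chain to $E_N$. Let $v_N$ be the lift of $v$ over $D_N$, and let $w_N$ be the part of $\tilde w$ formed by the simplices which meet the fibres over $D_N$. By compactness, each simplex of $w$ has only finitely many lifts to the infinite cyclic cover which meet a given lift of $p^{-1}(D)$. Hence $\Vert w_N\Vert_1$ is bounded independently of $N$. Consider the chain
\[
\tilde z-v_N-\partial w_N=\tilde u+(\tilde v-v_N)+\partial(\tilde w-w_N).
\]
The right hand side shows that it is a relative fundamental cycle of $E_N^\circ$ with boundary $s$. The left hand side shows that its norm is at most $N(\Vert E\Vert+\varepsilon)$ plus a constant independent of $N$. Since $\varepsilon$ is arbitrary, the lemma follows.
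\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{comp}
Let $B,B'$ be closed $H$-surfaces of the same genus $h\geq2$, with $[B]=[B']$ in $H_2(H,\Q)$. If $\pi_1(B)\to H$ is surjective and not injective, then $\Vert E(B)\Vert\leq\Vert E(B')\Vert$.
\end{thm}
\begin{proof}
Take $C$ and $d$ from Proposition \ref{maps}. The manifold $E(B'_{Nd}\#C)$ is the union of $E(B')^\circ_{Nd}$ and of the bundle over $C$ minus a disc. This second piece and the gluing map do not depend on $N$. Fix a relative fundamental cycle of it with boundary $-s$, and add it to the cycles of Lemma \ref{puncture}. Together with the maps of Proposition \ref{maps}, this gives
\[
(N+1)d\,\Vert E(B)\Vert\leq\Vert E(B'_{Nd}\#C)\Vert\leq Nd\,\Vert E(B')\Vert+o(N).
\]
Divide by $Nd$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compintro} and Corollary \ref{exactintro}]
By \cite{EE}, oriented bundles with fibre of genus $g\geq2$ are classified by $K(\Mod_g,1)$. Pull the universal bundle back to $K(H,1)$. Theorem \ref{compintro} is then a special case of Theorem \ref{comp}.

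If $\rho_*[B]=0$ in the rational homology of the image of $\rho$, then $\rho$ is not injective. We may therefore take $E'=F\times B$, and \eqref{bucher} gives $6\chi(E)\leq\Vert E\Vert\leq\Vert F\times B\Vert=6\chi(E)$.
\end{proof}

\section{Bundles with surjective monodromy}\label{sectfull}

In this section $H=\Mod_g$, and we prove Theorem \ref{fullintro}. Since $H$ has torsion, a surjective monodromy is never injective.

The signature is a linear function of $\rho_*[B]\in H_2(\Mod_g,\Q)$, and this function is non-zero for $g\geq3$ \cite{Me}. The space $H_2(\Mod_g,\Q)$ has dimension one for $g\geq3$ and vanishes for $g=2$ (see \cite{H1,KS}). Thus, in all cases, \emph{the signature determines the rational class of the base}.

The group $\Mod_g$ is generated by two elements $f_1,f_2$ \cite{Wa}. Let $Z$ be the $H$-surface of genus two whose standard generators $a_1,b_1,a_2,b_2$ are sent to $f_1,1,f_2,1$. It is full, and $[Z]=0$ because its monodromy factors through a free group. In particular $0\in I_g$.

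\subsection{Dependence on the characteristic numbers}

\begin{lem}\label{ratio}
Let $E,E'$ be surface bundles with the same fibre and the same ratio $\sigma/\chi$. If $E$ has surjective monodromy, then $\Vert E\Vert/\chi(E)\leq\Vert E'\Vert/\chi(E')$.
\end{lem}
\begin{proof}
Let $h,h'$ be the genera of the bases $B,B'$, and apply Lemma \ref{handle} to $B$. Replace $B$ by a full cover of degree $d(h'-1)$, and $B'$ by any connected cover of degree $d(h-1)$. The ratios are unchanged and the bases now have the same genus. The signatures are therefore equal, and so are the rational classes. Theorem \ref{compintro} applies.
\end{proof}

For $\tau\in I_g$ we can thus define $V_g(\tau):=\Vert E\Vert/\chi(E)$, using any bundle with surjective monodromy and ratio $\tau$. Reversing the orientation of the base shows that $I_g$ is symmetric and that $V_g$ is even.

\begin{lem}\label{convex}
The set $I_g$ contains all rational numbers between any two of its points, and $V_g$ is convex.
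\end{lem}
\begin{proof}
By Lemma \ref{handle}, two points $\tau_1,\tau_2\in I_g$ are the ratios of bundles $E_i=E(A_i\#T)$ with $A_i$ full. For positive integers $n_1,n_2$, put $E=E(n_1A_1\#n_2A_2\#T)$. This bundle has surjective monodromy, and
\[
\chi(E)=n_1\chi(E_1)+n_2\chi(E_2),\qquad\sigma(E)=n_1\sigma(E_1)+n_2\sigma(E_2).
\]
Every rational number strictly between $\tau_1$ and $\tau_2$ occurs in this way as $\sigma(E)/\chi(E)$.

The surface $(Nn_1A_1\#T)\#(Nn_2A_2\#T)$ maps to the base of $E$ with degree $N$: collapse one trivial handle and then use a cyclic covering. Its two summands are cyclic covers of the $A_i\#T$. Apply Lemma \ref{puncture} to each of them, with opposite boundary cycles. This gives
\[
N\Vert E\Vert\leq Nn_1\Vert E_1\Vert+Nn_2\Vert E_2\Vert+o(N).
\]
Hence $\Vert E\Vert\leq n_1\Vert E_1\Vert+n_2\Vert E_2\Vert$. After division by $\chi(E)$ this is the convexity inequality.
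\end{proof}

\subsection{Estimates uniform in the genus}

\begin{lem}\label{uniform}
There are constants $c,C_0>0$ such that, for every $g\geq3$, some $\tau_g\in I_g$ satisfies $\tau_g\geq c$ and $V_g(\tau_g)\leq C_0$.
\end{lem}
\begin{proof}
For each $g\geq3$ there is a bundle of positive signature, and adding $Z$ to its base gives a positive element of $I_g$. It is thus enough to treat large $g$. We use sums along sections, a standard way of raising the genus of the fibre (see for instance \cite{EK}).

By Harer's stability theorem \cite{H2}, for some $g_0$ every class in $H_2(\Mod_{g_0},\Z)$ comes from the mapping class group of the surface of genus $g_0$ with one boundary component. Hence there is a bundle $W\to B_0$ over a closed surface, with this bordered fibre and with trivialized boundary $B_0\times S^1$, such that $W\cup(B_0\times D^2)$ has signature $\sigma_0>0$. Let $W_1$ be the pull-back of $W$ to $B_1=B_0\#2T$.

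Write $g=ng_0+r$ with $n\geq1$ and $0\leq r<g_0$. Glue $n$ copies of $W_1$ to the product of $B_1$ with a surface of genus $r$ with $n$ boundary circles. The result is a bundle $E'\to B_1$ with fibre of genus $g$. By Novikov additivity $\sigma(E')=n\sigma_0$, so that $\sigma(E')/\chi(E')$ has a positive lower bound independent of $g$.

Cut the surface of genus $r$ into pairs of pants, annuli or a disc. Then $E'$ is assembled from $O(g)$ pieces taken from a fixed finite list, glued along standard copies of $B_1\times S^1$. Fixing relative fundamental cycles of these pieces with matching boundaries gives $\Vert E'\Vert=O(g)$. Thus $\Vert E'\Vert/\chi(E')$ is bounded independently of $g$.

Finally, replace the two trivial handles of $B_1$ by $Z$. This makes the monodromy surjective without changing $\chi$ or $\sigma$. Hence $\tau_g:=\sigma(E')/\chi(E')$ belongs to $I_g$, and $V_g(\tau_g)\leq\Vert E'\Vert/\chi(E')$ by Lemma \ref{ratio}.
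\end{proof}

\begin{proof}[Proof of Theorem \ref{fullintro}]
Lemmas \ref{ratio} and \ref{convex} give the description of $I_g$, the convexity of $V_g$, and $(i)$. If $\sigma(E)=0$, the rational class of the base vanishes, so $V_g(0)=6$ by Corollary \ref{exactintro}. Theorem \ref{lowintro} gives $V_g(\tau)\geq6+24|\tau|$, which completes $(ii)$. For $g=2$ there is nothing more to prove. For $g\geq3$ and $|\tau|\leq c$, convexity between $0$ and $\pm\tau_g$ gives
\[
V_g(\tau)\leq6+\frac{|\tau|}{\tau_g}\big(V_g(\tau_g)-6\big)\leq6+\frac{C_0}{c}\,|\tau|,
\]
which is $(iii)$.
\end{proof}

\end{document}
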